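\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate}
\newcommand{\g}{\mathfrak g}\newcommand{\kg}{\mathfrak k}\newcommand{\pg}{\mathfrak p}
\newcommand{\SO}{\mathrm{SO}}\newcommand{\SU}{\mathrm{SU}}\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\ve}{\varepsilon}\newcommand{\Ro}{\mathring R}\newcommand{\op}{\mathrm{op}}
\newcommand{\Lie}{\mathcal L}\newcommand{\Gr}{\mathcal G}\newcommand{\Nl}{\mathcal N}
\newcommand{\Pol}{\mathcal P}\newcommand{\Sm}{\mathcal S}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Rc}{Rc}\DeclareMathOperator{\sym}{sym}\DeclareMathOperator{\Ent}{Ent}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}

\title{Inhomogeneous Einstein metrics on compact simple Lie groups}
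\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that all but finitely many compact connected simple Lie groups admit Einstein metrics which are not homogeneous. The Killing metric is deformed at the same time in a left-invariant and in a right-invariant direction, both nearly neutral for the second variation of the total scalar curvature, and the Einstein equation is solved by perturbation in the inverse of the rank. On $\SO(N)$ and $\Sp(N)$, $N$ large, this gives at least $N^2/9$ pairwise non-homothetic examples.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Given a compact connected simple Lie group $G$, the Killing metric $g_B$ is Einstein, with $\Rc(g_B)=\frac14g_B$. This paper is concerned with whether the manifold $G$ also carries Einstein metrics which are not homogeneous. The following is known.

\begin{itemize}
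\item There are many other left-invariant Einstein metrics, beginning with those of Jensen \cite{J} and D'Atri--Ziller \cite{DZ}.

\item Inhomogeneous Einstein metrics exist on several symmetric spaces of rank one: on spheres (see e.g.\ \cite{B,BGK}) and, very recently, on complex projective spaces \cite{CR}. The usual tools are reduction to an ODE and Sasakian geometry. Apart from the products provided by the diffeomorphism $\mathrm{Spin}(8)\simeq\mathrm{Spin}(7)\times S^7$ and its quotients, we know of no example on a simple Lie group.

\item The Killing metric cannot be deformed through Einstein metrics on the orthogonal and symplectic groups of large rank \cite{K}, nor on $\SU(2n+1)$ \cite{BHMW}. It is stable on $\SO(N)$, neutrally stable on $\SU(N)$ and unstable on $\Sp(N)$, for $N$ large. Lauret \cite{L} showed that these three behaviors are already seen on left-invariant tensors. We refer to \cite{SS} for a survey.
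\end{itemize}

Our main result is the following.

\begin{theorem}\label{main}
For every $k\geq1$, all but finitely many compact connected simple Lie groups admit at least $k$ pairwise non-homothetic inhomogeneous Einstein metrics.
\end{theorem}

To describe the metrics, let $G$ be $\SO(N)$, $\SU(N)$ or $\Sp(N)$, acting on $\mathbb F^N$ with $\mathbb F=\mathbb R,\mathbb C,\mathbb H$, respectively. Let $K_p\subset G$ be the stabilizer of the subspace $\mathbb F^p$ and $\kg_p$ its Lie algebra. For $1\le p,q<N/2$, we say that a metric on $G$ is of \emph{type} $(p,q)$ if it is invariant under right translations by $K_p$ and left translations by $K_q$, and the Lie algebra of Killing fields of its universal cover is exactly $\kg_p\oplus\kg_q$. The space $K_q\backslash G/K_p$ is parametrized by the principal angles between a $p$-plane and a $q$-plane, so such a metric has cohomogeneity $\min\{p,q\}\ge1$.

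\begin{theorem}\label{types}
Fix $\theta<\frac12$ and $k\ge1$. For all sufficiently large $N$,
\begin{enumerate}[\rm(i)]
\item $\SO(N)$ and $\Sp(N)$ admit an Einstein metric of type $(p,q)$ for all $1\le p\le q\le\theta N$;
\item for every $m\equiv N \pmod 2$ with $1\le m\le 2k$, the group $\SU(N)$ admits an Einstein metric of type $(\frac{N-m}2,\frac{N-m'}2)$, where $m'=m$ or $m'=3m$.
\end{enumerate}
All these metrics satisfy $\Rc(g)=\frac14g$ and $(1-\frac CN)g_B\le g\le(1+\frac CN)g_B$, with $C=C(\theta,k)$.
\end{theorem}

Theorem \ref{main} follows. Indeed, $K_q$ contains the center, so the metrics are defined on every connected group with Lie algebra $\g$, and the set $\{p,q\}$ can be read from the two largest simple ideals of $\kg_p\oplus\kg_q$. With $\theta=0.48$, part (i) gives more than $N^2/9$ metrics. We have not computed how large $N$ must be, and the method says nothing about the exceptional groups.

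The starting point, recalled in \S\ref{kil}, is the first positive eigenvalue $\lambda_\tau$ of the Casimir operator on $\sym(\g)$ given in \cite[Table 1]{L}. Whatever the stability type of $g_B$, the corresponding eigenvalue of the Lichnerowicz Laplacian is within $O(1/N)$ of the critical value $\frac12$. It occurs twice, on left-invariant and on right-invariant tensors. We take one eigentensor of each kind, $A$ and $B$, and look for an Einstein metric with
$$
g^{-1}=I+\tfrac1N(sA+tB)+w,
$$
where $s,t\in\mathbb R$ and $w$ is a smaller correction. For $t=0$ one recovers left-invariant metrics from \cite{J,DZ}. For $st\ne0$ one has to solve a PDE in $\min\{p,q\}$ variables, which is written down in \S\ref{eq}.

The main difficulty is that the dimension grows as the parameter $1/N$ goes to zero. In \S\ref{red} we solve for $w$ to any order in $1/N$ by means of dimension-free estimates for polynomial tensors, and then show that the inverse of the linearized operator on H\"older spaces is bounded by a fixed power of $N$. Playing a high order approximation against a polynomial loss is a familiar scheme in adiabatic limit problems (see e.g.\ \cite{F}). Two equations in $(s,t)$ remain. In \S\ref{geo} we show that their solutions away from the axes are Einstein metrics of type $(p,q)$, and we find such solutions in \S\ref{osp} and \S\ref{uni}.

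\section{The Killing metric on a classical group}\label{kil}

From now on $N$ is large, $\ve:=1/N$ and $n:=\dim G\le3N^2$. Constants $C$, and those implicit in $O(\cdot)$ and $\asymp$, never depend on $N,p,q$. All identifications are made with $g_B$, whose Levi-Civita connection is $\nabla$. Thus symmetric $2$-tensors are self-adjoint operators, and $g_B$ is $I$. We write $|\cdot|$ for the pointwise Euclidean norm of a tensor, $\|\cdot\|_\infty$ for its supremum, $\|T\|_{C^k}:=\sum_{i\le k}\|\nabla^iT\|_\infty$, and $\|\cdot\|_\op$ for the pointwise operator norm. Integrals, $(\cdot,\cdot)$ and $\|\cdot\|_2$ refer to the Haar probability measure. For a symmetric $2$-tensor $v$ we set $v\cdot\nabla^2:=\sum v_{ab}\nabla^2_{a,b}$, and $\{v,z\}:=vz+zv$.

\subsection{Lichnerowicz Laplacian}
An orthonormal left-invariant frame $\{e_a\}$ identifies tensor fields with functions $G\to\g^{\otimes j}$. There are three representations of $\g$ on them: the derivative $\partial_a$ of the components, the pointwise action $\tau_a$ of $\ad e_a$, and the Lie derivative $\ell_a=\partial_a+\tau_a$. Each integrates to an action of $G$ preserving $\|\cdot\|_\infty$ and $\|\cdot\|_2$. Since $\nabla_a=\partial_a+\frac12\tau_a$, for a left-invariant $A$ with $Ae_a=\alpha_ae_a$ we have
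\begin{equation}\label{three}
A\cdot\nabla^2=\sum\alpha_a\left(\tfrac12\partial_a^2+\tfrac12\ell_a^2-\tfrac14\tau_a^2\right).
\end{equation}
The Lichnerowicz Laplacian is $\Delta_L=\nabla^*\nabla-\frac14\sum\tau_a^2=-\frac12\sum(\partial_a^2+\ell_a^2)$. On an irreducible $G\times G$-module $V\otimes V'$ it equals $\frac12(c(V)+c(V'))$, where $c$ is the Casimir constant, $c(\g)=1$. In particular, $\Delta_L$ commutes with $\nabla$. As $\nabla^*\nabla\le\Delta_L$, the norms $\|T\|_{H^k}:=\|(1+\Delta_L)^{k/2}T\|_2$ satisfy
\begin{equation}\label{sob}
\|\nabla^kT\|_2\le\|T\|_{H^k},\qquad \|\dv T\|_2\le\|T\|_{H^1}.
\end{equation}
On symmetric $2$-tensors we consider
$$
L:=\Delta_L-\tfrac12=\nabla^*\nabla-2\Ro,\qquad \Ro z=-\tfrac14\sum\ad e_a\,z\,\ad e_a .
$$
Recall that $|\ad X|=|X|$, that $\sum(\ad e_a)^2=-I$, and that left- and right-invariant symmetric $2$-tensors are divergence-free.

\subsection{The first eigenspace}
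A traceless Hermitian matrix $S$ over $\mathbb F$ defines $A_S\in\sym(\g)$, where $A_SX$ is the projection of $SX+XS$ on $\g$. These operators form an irreducible $G$-module $\Sm$ with Casimir constant $\lambda_\tau$. On the corresponding left- or right-invariant tensors,
\begin{equation}\label{eig}
\nabla^*\nabla=\tfrac{\lambda_\tau}4,\qquad \Ro=\tfrac{2-\lambda_\tau}8,\qquad L=\delta:=\tfrac{\lambda_\tau-1}2 .
\end{equation}

\begin{table}[h]
$$
\begin{array}{c|c|c|c}
G&\SO(N)&\SU(N)&\Sp(N)\\ \hline\rule{0pt}{13pt}
\lambda_\tau&\frac N{N-2}&1&\frac N{N+1}\\[1mm] \hline\rule{0pt}{13pt}
\delta&\frac1{N-2}&0&-\frac1{2(N+1)}
\end{array}
$$
\caption{The eigenvalue $\lambda_\tau$ (see \cite[Table 1]{L}) and the gap $\delta$.}\label{tab}
\end{table}

Let $S_p$ be the traceless part of the orthogonal projection on $\mathbb F^p$. We fix $1\le p,q<N/2$, and let $A$ be the left-invariant tensor defined by $A_{S_p}$ and $B$ the right-invariant tensor defined by $A_{S_q}$. Write $\g=\kg_p\oplus\pg_p$. The eigenvalues of $A$ are $1-\frac{2p}N$ on $\pg_p$, $2-\frac{2p}N$ and $-\frac{2p}N$ on the two diagonal blocks of $\kg_p$ and, for $\SU(N)$, $2-\frac{4p}N$ on the center of $\kg_p$. Hence $\|A\|_\op\le2$.

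By invariance, $\tr A_S^2$ and $\tr A_S^3$ are multiples of $\tr S^2$ and $\tr S^3$. For $p=1$ both equal $\dim\pg_1+O(1)$. Since $\tr S_p^2\asymp p$ and $\tr S_p^3=(1-\frac{2p}N)\tr S_p^2$, it follows that
\begin{equation}\label{traces}
|A|^2\asymp Np,\qquad \tr A^3=(1+O(\ve))\left(1-\tfrac{2p}N\right)|A|^2.
\end{equation}
The inversion $x\mapsto x^{-1}$ is an isometry, so every statement on $A$ has a counterpart for $B$.

Let $\Gamma$ be the group generated by the right translations by $K_p$, the left translations by $K_q$ and, if $G=\SU(N)$, complex conjugation. It preserves $A$ and $B$.

\begin{lemma}\label{gap}
\begin{enumerate}[\rm(i)]
\item $\Delta_L\ge\frac23$ on $\Gamma$-invariant vector fields.
\item $\Delta_L\ge\frac23$ on $\Gamma$-invariant symmetric $2$-tensors orthogonal to $I,A,B$.
\item If $X$ is a vector field on the universal cover of $G$, orthogonal to all Killing fields, then $\|X\|_{H^1}\le C\|\Lie_Xg_B\|_2$.
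\end{enumerate}
\end{lemma}

\begin{proof}
The Casimir constant is superadditive in the highest weight. On the fundamental representation contained in the $j$-th exterior power of the standard one it equals, respectively,
$$
\tfrac{j(N-j)}{2(N-2)},\qquad\tfrac{j(N-j)(N+1)}{2N^2},\qquad\tfrac{j(2N+2-j)}{4(N+1)},
$$
and it is at least $N/16$ on spin representations. So the non-trivial irreducible representations with $c<\frac43$ are the standard one and its dual, for which $c\to\frac12$, and summands of their twofold tensor products, for which $c\to1$. Thus if $\Delta_L<\frac23$ on $V\otimes V'$, then either its elements are left- or right-invariant, or both factors are standard up to duality. The standard representation has no nonzero $K_p$-fixed vector.

Neither has $\g$, except for the center of $\kg_p\subset\mathfrak{su}(N)$, which is reversed by conjugation. This gives (i). The module $\sym(\g)$ is the sum of $\mathbb RI$, $\Sm$ and two summands with $c\to2$, and $\Sm^{K_p}=\mathbb RA$, which gives (ii).

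For (iii) we use that $\frac12\|\Lie_Xg_B\|_2^2=((\Delta_L-\frac12)X,X)+\|\dv X\|_2^2$. On gradients this is the quadratic form of $2\Delta_L-\frac12$, and there $\Delta_L\ge\frac25$. A standard $V$ occurs only once in $V\otimes\g$, so the vector fields of standard type are gradients. Hence $\Delta_L\ge\frac23$ on the divergence-free fields orthogonal to the Killing fields.
\end{proof}

Let $\pi$ be the $L^2$-projection on the span of $A$ and $B$. These tensors are orthogonal and have constant length, so $\|\pi T\|_\infty\le\sqrt2\|T\|_2$. We fix a smooth function $\phi$ with $\phi(\lambda)=(\lambda-\frac12)^{-1}$ outside $(\frac13,\frac23)$ and $\phi=0$ on $[\frac25,\frac35]$, and set $\Gr:=\phi(\Delta_L)$. This operator commutes with all isometries, and on $\Gamma$-invariant symmetric $2$-tensors $L\Gr=1-\pi$ and $\pi\Gr=0$.

\subsection{Dimension-free estimates}
Let $\Pol_d$ be the space of tensor fields of a given rank whose components are real polynomials of degree $\le d$ in the entries of $x\in G$. It is preserved by $G\times G$, and $\nabla$ does not raise the degree. Note that $A\in\Pol_0$ and $B\in\Pol_4$. Constants in estimates on $\Pol_d$ may depend on $d$ and on the rank of the tensors.

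\begin{lemma}\label{poly}
For $T\in\Pol_d$, the tensors $\Delta_LT$, $\Gr T$, $A\cdot\nabla^2T$ and $\nabla T$ have sup norm at most $C\|T\|_\infty$.
\end{lemma}

\begin{proof}
Consider a compact group acting isometrically on a finite-dimensional normed space. Suppose that its Casimir operator $\Omega$ has at most $l$ distinct eigenvalues, all in $[0,l]$. The operator $E=e^{-\Omega}$ is an average of isometries against the heat kernel, so $\|E\|\le1$. It is diagonalizable, with eigenvalues $\mu_i\in[e^{-l},1]$. For a smooth function $\psi$, Newton's interpolation formula gives
$$
\psi(E)=\sum_{i<l}\psi[\mu_1,\dots,\mu_{i+1}]\prod_{j\le i}(E-\mu_j),\qquad\text{so}\qquad \|\psi(E)\|\le\sum_{i<l}\tfrac{2^i}{i!}\sup_{[e^{-l},1]}|\psi^{(i)}|.
$$
Hence any fixed smooth function of $\Omega$ is bounded in terms of $l$ only.

Under each of $\partial,\ell,\tau$, the irreducible constituents of $\Pol_d$ occur in tensor powers of bounded order of the standard representation and its dual. The Casimir operator of $\g$ therefore has boundedly many eigenvalues, of bounded size. The same holds for the Casimir operators of the two blocks and of the center of $\kg_p$, taken with respect to $g_B$, which are dominated by that of $\g$. This proves the claim for $\Delta_L$ and $\Gr$. It also proves it for $A\cdot\nabla^2$, which by \eqref{three} is a linear combination of such Casimir operators with bounded coefficients.

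Finally, $|\nabla T|^2=\la\nabla^*\nabla T,T\ra-\frac12\Delta_L|T|^2$, where $|T|^2\in\Pol_{2d}$ and $\Delta_L-\nabla^*\nabla$ is pointwise bounded.
\end{proof}

Although $|A|$ can be of size $N$, multiplication by $A$ and by its derivatives is bounded.

\begin{lemma}\label{mult}
\begin{enumerate}[\rm(i)]
\item The contraction of $\nabla A$ with a vector $X$, in any of the three slots, has norm at most $2|X|$.
\item $|z\cdot\nabla^2A|\le C|z|$ for every symmetric $2$-tensor $z$.
\item $\|A\cdot\nabla^2T\|_2\le C\|T\|_{H^2}$ for every tensor field $T$ of rank $\le2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from $\nabla_XA=\frac12[\ad X,A]$. For (ii), the total skew-symmetry of the structural constants gives
$$
z\cdot\nabla^2A=\tfrac14\sum z_{ab}[\ad e_a,[\ad e_b,A]]=-\{\Ro z,A\}-\tfrac12\sum\alpha_a\ad e_a\,z\,\ad e_a .
$$
Now $\sum|\tr(\ad e_a\,z\,\ad e_a\,z')|\le\sum|\ad e_a\,z||\ad e_a\,z'|\le|z||z'|$, which bounds the last sum and also shows that $|\Ro z|\le\frac14|z|$.

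For (iii), in a unitary representation of $\g$ with Casimir operator $\Omega$, the operator $\sum\alpha_ae_a^2$ commutes with $\Omega$ and lies between $-2\Omega$ and $2\Omega$. We apply this to the three terms in \eqref{three}. The Casimir operators of $\partial$ and $\ell$ commute and add up to $2\Delta_L$, and that of $\tau$ is bounded.
\end{proof}

\section{The Einstein equation}\label{eq}

We describe a metric $g$ by its inverse $u=I+v$. Set
$$
\Theta_{iab}:=\sum_k\left(u_{ik}\nabla_kv_{ab}-u_{ak}\nabla_kv_{ib}-u_{bk}\nabla_kv_{ia}\right),
$$
viewed as a linear map from $2$-tensors (indices $a,b$) to vectors (index $i$). The difference of the two Levi-Civita connections is $D:=\nabla^g-\nabla=\frac12\Theta\,(u^{-1}\otimes u^{-1})$, and $W:=D(u)$ is DeTurck's vector field. The usual Ricci--DeTurck formula \cite[Lemma 2.1]{S}, written for the inverse metric, is
$$
u\left(2\Rc(g)-\Lie_Wg\right)u=u\cdot\nabla^2u+\{u,\Ro u\}-2D(u\otimes u)D^t.
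$$
Hence $2\Rc(g)-\Lie_Wg=\frac12g$ if and only if
\begin{equation}\label{F}
F(v):=Lv+\Nl(v)=0,\qquad \Nl(v):=-v\cdot\nabla^2v-\{v,\Ro v\}+\tfrac12\Theta\,(u^{-1}\otimes u^{-1})\,\Theta^t .
\end{equation}
We denote by $Q(v,v)$ and $Q_3(v)$ the quadratic and cubic parts of $\Nl$, with $Q$ symmetric and bilinear. Only the last summand in \eqref{F} has terms of degree $\ge3$. Each of them consists of two factors $\nabla v$, with one free index each, and of copies of $v$ acting as operators on their slots.

We fix $R\ge1$, on which constants may depend, and set
$$
v_0:=\ve(sA+tB),\qquad |s|,|t|\le R.
$$
By \eqref{traces} and Lemma \ref{poly}, $\|v_0\|_{C^3}=O(1)$. We call $v=v_0+w$ \emph{admissible} if $\|w\|_{C^2}=O(\ve)$. In that case, \eqref{eig} and Lemma \ref{mult} give
\begin{equation}\label{adm}
\|v\|_\op+\|\Ro v\|_\op+\|\Theta\|_\op\le C\ve,\qquad|\iota_X\nabla v|\le C\ve|X|,\qquad |\Theta|\le C,
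\end{equation}
where $\iota_X$ is the contraction in any slot.

\begin{lemma}\label{lin}
If $v$ is admissible, then $\Nl'(v)z=-v\cdot\nabla^2z+b(z)$, where $|b(z)|\le C\ve(|z|+|\nabla z|)$. Moreover,
$$
\|\Nl'(v)z\|_2\le C\ve\|z\|_{H^2}\quad\text{for all }z,\qquad \|\Nl'(v)z\|_\infty\le C\ve\|z\|_\infty\quad\text{for }z\in\Pol_d .
$$
The same estimates hold for $2Q(v,z)$, and for the map $\Nl_r$ obtained from $\Nl$ by replacing $u^{-1}$ with $\sum_{i\le r}(-v)^i$.
\end{lemma}

\begin{proof}
The term $z\cdot\nabla^2v$ is bounded by Lemma \ref{mult}(ii), and the curvature terms by \eqref{adm}. The variation of $\Theta$ has norm at most $C(|z|+|\nabla z|)$, and it is composed with a map of operator norm $O(\ve)$. The variation of $u^{-1}\otimes u^{-1}$ contributes at most $C|\Theta|\|\Theta\|_\op|z|$. This bounds $b$. The two estimates follow from \eqref{sob} and Lemmas \ref{mult}(iii) and \ref{poly}.
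\end{proof}

In particular, the polynomial tensors
\begin{equation}\label{second}
w':=-\Gr Q(v_0,v_0),\qquad T(v_0):=Q_3(v_0)+2Q(v_0,w')
\end{equation}
satisfy $\|w'\|_{C^3}=O(\ve)$ and $\|T(v_0)\|_\infty=O(\ve^2)$. Here we have used that, by \eqref{adm}, the terms of degree $\ge3$ in $\Nl(v_0)$ are $O(\ve^2)$.

\section{Reduction to two parameters}\label{red}

H\"older norms are defined by means of the components of a tensor, the derivatives $\partial_a$ and the distance of $g_B$. In this section powers of $N$ are often harmless, so the precise convention does not matter.

\subsection{The linearized operator}

\begin{lemma}\label{inv}
Let $v=v_0+w$ be $\Gamma$-invariant with $\|w\|_{C^3}\le C_1\ve$. On $\Gamma$-invariant tensors orthogonal to $A$ and $B$, the operator $M:=(1-\pi)F'(v):C^{2,1/2}\to C^{0,1/2}$ is invertible and $\|M^{-1}\|\le N^\kappa$, where $\kappa$ depends only on $R$ and $C_1$.
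\end{lemma}

\begin{proof}
By Lemmas \ref{gap}(ii) and \ref{lin}, $M:H^2\to L^2$ is an $O(\ve)$ perturbation of $L$, and its inverse has norm at most $C$. By elliptic regularity it only remains to prove the estimate. Let $\|Mz\|_{C^{0,1/2}}\le1$. Then $\|z\|_{H^2}\le C$, so $\|\pi F'(v)z\|_{C^1}\le C$, and therefore $|F'(v)z|\le C$ and $\|F'(v)z\|_{C^{0,1/2}}\le N^C$.

\emph{Step 1: an $L^n$ bound.} We have $|u\cdot\nabla^2z|\le C(1+|z|+|\nabla z|)$ and $\frac12\le u\le2$. Since $v_0$ is divergence-free, $|\dv u|\le\sqrt n\,|\nabla w|\le C$. Hence $y:=1+|z|^2$ satisfies
$$
-\dv(u\nabla y)\le-|\nabla z|^2+C|z|(1+|z|+|\nabla z|)\le Cy .
$$
Multiplying by $y^{j-1}$, we obtain $\int|\nabla y^{j/2}|^2\le Cj\int y^j$ for every real $j\ge2$. As $\Rc(g_B)=\frac14g_B$, the Bakry--\'Emery inequality \cite{BE} reads $\Ent(f^2)\le8\int|\nabla f|^2$, where $\Ent(h)=\int h\log h-\int h\log\int h$. As in Gross's proof of hypercontractivity,
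$$
\frac d{dj}\log\|y\|_{L^j}=\frac{\Ent(y^j)}{j^2\int y^j}\le\frac Cj,\qquad\text{so}\qquad\|y\|_{L^j}\le j^C\|y\|_{L^2}.
$$
The case $j=4$ and the inequality $\|y\|_{L^2}\le\|y\|_{L^1}^{1/3}\|y\|_{L^4}^{2/3}$ give $\|y\|_{L^2}\le C\|y\|_{L^1}\le C$. Thus $\|y\|_{L^n}\le N^C$.

\emph{Step 2: a pointwise bound.} The diameter of $G$ is at most $CN$ by Myers' theorem. By Bishop--Gromov, a ball of radius $h\le1$ has measure at least $(h/CN)^n$, so it contains a point where $y\le N^C/h$. Consequently,
\begin{equation}\label{sup}
\|z\|_\infty\le h\|\nabla z\|_\infty+N^Ch^{-1/2}.
\end{equation}

\emph{Step 3: the Schauder constant.} We claim that
\begin{equation}\label{sch}
\|z\|_{C^{2,1/2}}\le N^C\left(\|F'(v)z\|_{C^{0,1/2}}+\|z\|_\infty\right).
\end{equation}
The heat kernel $P_\sigma$ of $\mathbb R^n$ satisfies $\int|\partial^\alpha P_\sigma(x)||x|^{1/2}dx\le Cn^{1/4}\sigma^{1/4-|\alpha|/2}$ for $|\alpha|=2,3$, by Cauchy--Schwarz. For $f$ of compact support, $\partial_{ij}f=\int_0^\infty\partial_{ij}P_\sigma*\Delta f\,d\sigma$. Comparing the values at $x$ and $x'$ and splitting the integral at $\sigma=|x-x'|^2$, we get $[\partial_{ij}f]_{1/2}\le Cn[\Delta f]_{1/2}$. After a linear change of variables, the same holds with constant $N^C$ for any constant coefficient operator with eigenvalues in $[\frac12,2]$.

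The operator $F'(v)$ has scalar principal part. In exponential coordinates at any point, its coefficients have $C^1$ norm at most $N^C$ on the unit ball, because $\|\ad X\|_\op\le|X|$. We freeze the principal coefficients at the center, and apply the Euclidean estimate to the components of $\chi z$, where $\chi$ is a cut-off function at scale $N^{-C'}$. For $C'$ large, the error of top order is absorbed, and the remaining errors are at most $N^{C''}\|z\|_{C^2}$. Taking difference quotients gives $\|z\|_{C^2}\le N^C(h^{1/2}\|z\|_{C^{2,1/2}}+h^{-2}\|z\|_\infty)$ for $h\le1$. With $h$ a negative power of $N$, \eqref{sch} follows.

The lemma follows from \eqref{sch} and \eqref{sup}, again with $h$ a negative power of $N$.
\end{proof}

\subsection{Solving modulo $A$ and $B$}

\begin{proposition}\label{LS}
For $N$ large there is a continuous family $w=w(s,t)$, $|s|,|t|\le R$, of $\Gamma$-invariant tensors of class $C^{2,1/2}$ such that $\pi w=0$, $(1-\pi)F(v_0+w)=0$ and
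\begin{equation}\label{close}
\|w-w'\|_{C^2}+\|w-w'\|_{H^2}=O(\ve^2).
\end{equation}
If $p=q$ and $s=t$, then $w$ is invariant under inversion.
\end{proposition}

\begin{proof}
Let $r$ be an integer, to be chosen independently of $N$. Define
$$
w_0:=0,\qquad w_{j+1}:=-\Gr\Nl_r(v_0+w_j),\quad 0\le j<r.
$$
These are $\Gamma$-invariant polynomial tensors, of degree bounded in terms of $r$, and $w_1=w'+O(\ve^2)$. Lemmas \ref{poly} and \ref{lin} give inductively that $\|w_{j+1}-w_j\|_\infty\le C_r\ve^{j+1}$. It follows that
$$
Lw_r+(1-\pi)\Nl_r(v_0+w_r)=(1-\pi)\big(\Nl_r(v_0+w_r)-\Nl_r(v_0+w_{r-1})\big)
$$
has $C^1$ norm at most $C_r\ve^{r+1}$. Since $\|v_0+w_r\|_\op=O(\ve)$, replacing $\Nl_r$ with $\Nl$ costs at most $C_r\ve^r$. As $(1-\pi)Lv_0=0$, we have
$$
\|(1-\pi)F(v_0+w_r)\|_{C^1}\le C_r\ve^r,\qquad\|w_r-w'\|_{C^3}+\|w_r-w'\|_{H^2}\le C_r\ve^2 .
$$
The second estimate shows that, for $N$ large depending on $r$, $\|w_r\|_{C^3}\le C_1\ve$ with $C_1$ \emph{independent of $r$}. So Lemma \ref{inv} applies to $v_0+w_r$ with an exponent $\kappa$ independent of $r$.

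The map $F$ is a fixed polynomial expression in $v$, $\nabla v$, $\nabla^2v$ and $u^{-1}$. Enlarging $\kappa\in\mathbb N$, we may thus assume that $\|F''\|\le N^\kappa$ on the $C^{2,1/2}$ ball of radius $N^{-\kappa}$ about $v_0+w_r$. We may also assume that the above error is at most $N^\kappa\ve^r$ in $C^{0,1/2}$, and that the $C^2$ and $H^2$ norms are at most $N^\kappa$ times the $C^{2,1/2}$ norm. Take $r:=4\kappa+4$. Then
$$
z\longmapsto z-M^{-1}(1-\pi)F(v_0+w_r+z)
$$
is a contraction of the ball of radius $\ve^{2\kappa+3}$ in the domain of $M$. We set $w:=w_r+z$, where $z$ is its fixed point. The construction is continuous in $(s,t)$, and it commutes with inversion when $p=q$ and $s=t$.
\end{proof}

\subsection{The reduced equations}
The tensor $v=v_0+w(s,t)$ solves \eqref{F} if and only if the continuous functions
$$
f_1(s,t):=\frac{(F(v),A)}{\ve^2|A|^2},\qquad f_2(s,t):=\frac{(F(v),B)}{\ve^2|B|^2}
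$$
both vanish.

\begin{lemma}\label{exp}
For any $w$ satisfying $\pi w=0$ and \eqref{close},
$$
\frac{(F(v_0+w),A)}{\ve^2|A|^2}=N\delta\,s+\left(\tfrac12+O(\ve)\right)\left(1-\tfrac{2p}N\right)s^2+\frac{(T(v_0),A)}{\ve^2|A|^2}+O(|A|^{-2}).
$$
\end{lemma}

\begin{remark}
The quadratic term comes from the invariant $\tr S^3$. For $\SU(N)$, this is the invariant which obstructs Einstein deformations of $g_B$ in \cite{BHMW}.
\end{remark}

\begin{proof}
We first show that
\begin{equation}\label{exp2}
(\Nl(v_0+w),A)=(Q(v_0,v_0)+T(v_0),A)+O(\ve^2).
\end{equation}
For two maps $\Theta_1,\Theta_2$ from $2$-tensors to vectors, $|\la\Theta_1\Theta_2^t,A\ra|\le2|\Theta_1||\Theta_2|$. So the terms of degree $\ge4$, which contain two operator factors of size $O(\ve)$, contribute $O(\ve^2)$. The same is true of $Q_3(v_0+w)-Q_3(v_0)$: a factor $\nabla w$ has norm $O(\ve)$, and $w$ acting on a slot of $\nabla v_0$ gives a tensor of norm $O(\ve|w|)$ by \eqref{adm}.

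By Lemma \ref{lin} and \eqref{close}, the quadratic part equals $Q(v_0,v_0)+2Q(v_0,w')+Q(w',w')$ up to $O(\ve^3)$ in $L^2$. As $|A|\le CN$, it remains to see that $(Q(w',w'),A)=O(\ve^2)$. This is clear except for the term
\begin{equation}\label{parts}
-(w'\cdot\nabla^2w',A)=\int\la\nabla_{\dv w'}w',A\ra+\int\sum_b\la\nabla_bw',\nabla_{w'e_b}A\ra .
\end{equation}
The last integral is $O(\ve^2)$ by Lemma \ref{mult}(i). If $Y$ is a left- or right-invariant unit field, then $\Lie_Yv_0\in\Pol_4$ has sup norm $O(\ve)$, so $\Lie_Yw'=-2\Gr Q(v_0,\Lie_Yv_0)=O(\ve^2)$. At each point, a covariant derivative is the mean of two such Lie derivatives. Hence $|\nabla_Xw'|\le C\ve^2|X|$, and by \eqref{sob} the first integral in \eqref{parts} is $O(\ve\cdot\ve^2\cdot N)$. This proves \eqref{exp2}.

Next, $G\times G$ acts on the pair $(A,B)\in\Sm\times\Sm$ through each factor separately, and $\Sm$ has no invariant linear form. So $(Q(A,B),A)=(Q(B,B),A)=0$. The cyclic sum of $\nabla A$ vanishes, so for $v=A$ the linear part of $\Theta_{iab}$ is $2\nabla_iA_{ab}$. Integrating by parts, we get
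$$
(Q(A,A),A)=3\sum\alpha_a|\nabla_aA|^2-2\tr(A^2\Ro A).
$$
Since $\nabla_XA=0$ for $X\in\kg_p$, the sum equals $(1-\frac{2p}N)|\nabla A|^2$. By \eqref{eig} and \eqref{traces}, the right-hand side is $(\frac34-\frac14+O(\ve))(1-\frac{2p}N)|A|^2$. Finally, $(L(v_0+w),A)=\delta\ve s|A|^2$.
\end{proof}

\section{Geometry of the solutions}\label{geo}

Equation \eqref{F} only says that $g$ is a Ricci soliton, and $g$ could a priori have more isometries than those in $\Gamma$. We now deal with both points.

\begin{proposition}\label{type}
Suppose that $f_1(s,t)=f_2(s,t)=0$ and $1/R\le|s|,|t|\le R$. If $N$ is large, then $g=(I+v_0+w(s,t))^{-1}$ satisfies $\Rc(g)=\frac14g$ and is of type $(p,q)$.
\end{proposition}

\begin{proof}
The metric is smooth by elliptic regularity, and $2\Rc(g)-\Lie_Wg=\frac12g$. The contracted Bianchi identity gives $\tr_g(\nabla^g)^2W+\Rc(g)W=0$, that is, $(\Lie_W\nabla^g)(u)=0$. We take the Lie derivative of the identity $W=D(u)$ along $W$. Since $(\Lie_W\nabla)(u)=u\cdot\nabla^2W+(\Ro u)W$, we obtain
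$$
u\cdot\nabla^2W+(\Ro u)W=D(\Lie_Wu),
$$
or equivalently,
$$
\left(\Delta_L-\tfrac12\right)W=v\cdot\nabla^2W+(\Ro v)W-D(\Lie_Wu).
$$
By \eqref{adm} and Lemma \ref{mult}(iii), the right-hand side has $L^2$ norm at most $C\ve\|W\|_{H^2}$. As $W$ is $\Gamma$-invariant, Lemma \ref{gap}(i) forces $W=0$. So $g$ is Einstein.

Let $X$ be a Killing field of $g$ on the universal cover. Write $X=Y+Y'+X_1$, with $Y$ left-invariant, $Y'$ right-invariant and $X_1$ orthogonal to all Killing fields of $g_B$. After subtracting an element of the Lie algebra of $\Gamma$, we may assume that $Y\in\pg_p$ and $Y'\in\pg_q$. We must show that $X=0$. By symmetry, assume that $|Y'|\le|Y|$.

For any vector field $Z$, \eqref{adm} gives $\|\Lie_Zv\|_2\le C\ve\|Z\|_{H^1}$. Since $\Lie_XI=-\Lie_Xv$, Lemma \ref{gap}(iii) yields $\|X_1\|_{H^1}\le C\ve\|X\|_{H^1}$, and so
\begin{equation}\label{X1}
\|X_1\|_{H^1}\le C\ve|Y|.
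\end{equation}
Consider the left-invariant tensor $A':=\Lie_YA\in\Sm$. As $\pg_p$ is $K_p$-irreducible, $|A'|^2=\lambda_\tau|A|^2|Y|^2/\dim\pg_p\asymp|Y|^2$. We pair the equation $\Lie_Xu=0$ with $A'$. First, $(\Lie_XI,A')=0$ because $A'$ is divergence-free. Second, $B$ and $w$ are $\Gamma$-invariant and orthogonal to $A$, hence orthogonal to the whole left-invariant copy of $\Sm$. This copy is a $G\times G$-module, so it is also orthogonal to their Lie derivatives along $Y+Y'$. Since $\Lie_{Y'}A=0$, what remains is
$$
0=\ve s|A'|^2+(\Lie_{X_1}v,A')=\ve s|A'|^2+O(\ve^2|Y|^2).
$$
As $|s|\ge1/R$, we conclude that $Y=0$. Then $Y'=0$, and $X_1=0$ by \eqref{X1}.
\end{proof}

The comparison between $g$ and $g_B$ in Theorem \ref{types} follows from \eqref{adm}. It only remains to find zeros of $(f_1,f_2)$ away from the axes.

\section{Orthogonal and symplectic groups}\label{osp}

\begin{proof}[Proof of Theorem \ref{types}(i)]
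We have $\|T(v_0)\|_\infty=O(\ve^2)$ and $|A|^{-1}=O(N^{-1/2})$. So Lemma \ref{exp} gives
$$
f_1(s,t)=\tfrac12\left(1-\tfrac{2p}N\right)s(s-s_0)+O(N^{-1/2}),\qquad s_0:=-\frac{2N\delta}{1-2p/N}.
$$
The same formula holds for $f_2$, with $q,t,t_0$ in place of $p,s,s_0$. According to Table \ref{tab}, $2N\delta$ tends to $2$ for $\SO(N)$ and to $-1$ for $\Sp(N)$. We take $R:=4/(1-2\theta)$. For $N$ large and $p,q\le\theta N$, we have $1/R\le|s|,|t|\le R$ on the square $|s-s_0|,|t-t_0|\le\frac12$. Moreover, $f_1$ has opposite signs on the two sides $s=s_0\pm\frac12$, and so does $f_2$ on the sides $t=t_0\pm\frac12$. By the Poincar\'e--Miranda theorem they have a common zero in the square, and Proposition \ref{type} applies.
\end{proof}

\begin{remark}
For $G=\SO(N)$, $p=1$ and $t=0$, one has $\ve s_0\sim-2/N$. This agrees with Jensen's metric for $\SO(N-1)\subset\SO(N)$, whose parameter is $\frac{N-3}{N-1}$ (see \cite[\S7]{L}).
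\end{remark}

\section{Unitary groups}\label{uni}

For $G=\SU(N)$ we have $\delta=0$, so the quadratic term has to be balanced against the cubic one. This is possible when $m:=N-2p$ and $m':=N-2q$ are bounded, which we assume from now on. Note that $|A|\asymp N$.

\begin{lemma}\label{cubic}
There is a number $\gamma$, depending only on $N$ and bounded by a universal constant, such that
$$
2Nf_1=s(ms-s^2-\gamma t^2)+O(\ve),\qquad 2Nf_2=t(m't-t^2-\gamma s^2)+O(\ve).
$$
\end{lemma}

\begin{proof}
The cubic map $T$ in \eqref{second} commutes with all isometries. So $(T(A+B),A)$, as a polynomial on $\Sm\times\Sm$, is invariant under $G$ in each variable separately. Its parts of bidegree $(3,1)$ and $(1,3)$ therefore vanish, and its part of bidegree $(2,2)$ is $c_N|A|^2|B|^2$. By inversion, the same $c_N$ occurs in $(T(A+B),B)$. Moreover, $|A|^2$ and $|B|^2$ are proportional to $N^2-m^2$ and $N^2-m'^2$, so up to a factor $1+O(\ve^2)$ they depend only on $N$. Lemma \ref{exp} now gives
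\begin{equation}\label{beta}
2Nf_1=s(ms-\beta s^2-\gamma t^2)+O(\ve)
\end{equation}
for some $\beta=\beta(N,p)$ and $\gamma=\gamma(N)$, and similarly for $f_2$. Both numbers are universally bounded, because $T(v_0)=O(\ve^2)$ for $|s|,|t|\le1$.

We determine $\beta$ by means of a left-invariant Einstein metric from \cite{DZ}. Put $\bar p:=N-p$, and rescale $g_B$ by factors $x_0,x_1,x_2,1$ on the center of $\kg_p$, $\mathfrak{su}(p)$, $\mathfrak{su}(\bar p)$ and $\pg_p$, respectively. The resulting metric is Einstein with constant $\rho$ when
$$
4\rho=x_0=\frac p{Nx_1}+\frac{\bar px_1}N=\frac{\bar p}{Nx_2}+\frac{px_2}N=2-\frac{(p^2-1)x_1}{pN}-\frac{(\bar p^2-1)x_2}{\bar pN}-\frac{x_0}{p\bar p}.
$$
For $x_1=p\sigma$, $x_2=\bar p\sigma$ and $x_0=(\sigma^{-1}+p\bar p\sigma)/N$, this reduces to
$$
(N^2-p\bar p-1)\sigma^2-2N\sigma+1+\tfrac1{p\bar p}=0.
$$
In terms of $y=N\sigma/2$, the coefficients are within $O(\ve^2)$ of those of $3y^2-4y+1$, so there is a root $y=1+O(\ve^2)$. Then $(x_0,x_1,x_2)=(1,1-m\ve,1+m\ve)+O(\ve^2)$.

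After scaling to $\rho=\frac14$, the inverse $I+v$ of this metric satisfies $\|v-\ve mA\|_\op=O(\ve^2)$. Hence $v=\ve sA+w$ with $s=m+O(\ve)$, $\pi w=0$, $w\in\Pol_0$ and $|w|=O(\ve)$. The field $W$ is left-invariant and $\Gamma$-invariant, so it vanishes and $F(v)=0$. Thus $w=-\Gr\Nl(v)$, which implies \eqref{close} by Lemmas \ref{lin} and \ref{poly}. Lemma \ref{exp} therefore applies to $w$, and the right-hand side of \eqref{beta} vanishes for this $s$ and $t=0$. It follows that $\beta=1+O(\ve)$.
\end{proof}

The value of $\gamma$ will not be needed.

\begin{proof}[Proof of Theorem \ref{types}(ii)]
Consider the system
$$
x-x^2-\gamma y^2=0,\qquad 3y-y^2-\gamma x^2=0 .
$$
For $\gamma=-1$ it has the solution $(\frac98,-\frac38)$, with Jacobian determinant $-3$. Fix a small closed disc about this point which does not meet the axes and contains no other solution. By degree theory, there is a universal $\eta>0$ such that, if $|\gamma+1|\le\eta$, then every continuous perturbation of the system of size at most $\eta$ has a zero in the disc.

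If $|\gamma+1|\le\eta$, we take $m'=3m$ and $(s,t)=(mx,my)$. After dividing the expressions in Lemma \ref{cubic} by $m^2s$ and $m^2t$, we obtain a common zero of $f_1$ and $f_2$.

If $|\gamma+1|>\eta$, we take $m'=m$. By Proposition \ref{LS}, $v$ is invariant under inversion when $s=t$, so $f_1(s,s)=f_2(s,s)$. Now
$$
2Nf_1(s,s)=s^2\left(m-(1+\gamma)s\right)+O(\ve)
$$
has opposite signs at $\frac m{2(1+\gamma)}$ and $\frac{2m}{1+\gamma}$, and so it vanishes in between.

In both cases, $1/R\le|s|,|t|\le R$ for some $R$ which depends only on $k$ and can be fixed in advance. Proposition \ref{type} concludes the proof.
\end{proof}

\end{document}
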